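\documentclass[10pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\G}{\Gamma}
\newcommand{\ba}{\backslash}
\newcommand{\br}{\mathbb R}
\newcommand{\z}{\mathbb Z}
\newcommand{\e}{\epsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\m}{\mathsf m}
\newcommand{\sN}{\mathsf N}
\newcommand{\sa}{\mathsf a}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cX}{\mathcal X}
\newcommand{\BMS}{\mathrm{BMS}}
\newcommand{\BR}{\mathrm{BR}}
\newcommand{\Haar}{\mathrm{Haar}}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\supp}{\operatorname{supp}}

\title{Local mixing on non-periodic covers}
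\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Oh and Pan proved local mixing of the frame flow on abelian covers of convex cocompact rank one manifolds. We show that no deck group is needed. Local mixing holds on every cover, regular or not, whose coset graph is volume doubling and satisfies the Poincar\'e inequality, and the rate is comparable to the volume of a ball of radius $\sqrt t$. These two conditions are also necessary for the uniform form of the estimate. For stationary ergodic covers modelled on $\z^d$, or on a nilpotent group of growth degree $d$, the rate is almost surely asymptotic to a constant multiple of $t^{d/2}$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
Let $G$ be the identity component of the isometry group of a rank one symmetric space $\tilde X$ of non-compact type. Let $\G_0<G$ be torsion-free, Zariski dense and convex cocompact, for instance the fundamental group of a closed hyperbolic $3$-manifold. The frame flow is the right action of the one-parameter subgroup $A=\{a_t\}$ which lifts the geodesic flow. We write $D$ for the volume entropy of $\tilde X$ and $\delta$ for the critical exponent of $\G_0$.

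For any subgroup $\G<\G_0$, the Haar measure $dx$, the Bowen--Margulis--Sullivan measure $\m^{\BMS}$ and the Burger--Roblin measures $\m^{\BR_\pm}$ of $\G_0\ba G$ lift to $\G\ba G$. We normalize them so that $\m^{\BMS}(\G_0\ba G)=1$. When $\G$ has infinite index, correlations tend to zero, and \emph{local mixing} means that they have a non-trivial limit after renormalization.

\begin{thm}[Oh--Pan {\cite[Theorem 1.6]{OP}}]\label{op}
If $\G$ is normal in $\G_0$ with quotient $\z^d$, there is $\sigma>0$ such that for all $\psi_1,\psi_2\in C_c(\G\ba G)$,
$$\lim_{t\to+\infty}t^{d/2}e^{(D-\delta)t}\int\psi_1(xa_t)\psi_2(x)\,dx=\frac{\m^{\BR_+}(\psi_1)\,\m^{\BR_-}(\psi_2)}{(2\pi\sigma)^{d/2}} .$$
\end{thm}

The case $d=0$ is due to Winter \cite{Wi}, after Babillot \cite{Ba} and Roblin \cite{Ro}. Later work treats abelian covers of surfaces with cusps \cite{Pan} and gives complete asymptotic expansions on abelian covers (\cite{DNP}, \cite{CLM}). Katsuda \cite{Ka} studies heat kernels and closed geodesics on nilpotent covers. All of these results on infinite covers use harmonic analysis on the deck group.

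Most covers have no deck transformations. By Agol's theorem \cite{Ag}, the fundamental group of a closed hyperbolic $3$-manifold virtually surjects onto free groups of every finite rank. Consequently every connected graph of bounded degree is quasi-isometric to some cover of that manifold. We will show that local mixing follows from the large-scale geometry of the cover alone.

\subsection{Local mixing theorem}
Fix a finite symmetric generating set $S$ of $\G_0$, and let $\G<\G_0$ be \emph{any} subgroup. Its coset graph is $Y=\G\ba\G_0$, with $y$ joined to $ys$ for $s\in S$. Let $y_0$ be the trivial coset, $d_Y$ the graph metric, and $V(y,r)$ the cardinality of the closed ball $B(y,r)$. Put $|\nabla v|^2(y)=\sum_{s\in S}|v(ys)-v(y)|^2$. Volume doubling and the Poincar\'e inequality are the conditions
\begin{gather}
V(y,2r)\le C\,V(y,r),\tag{D}\\
\min_{c\in\br}\sum_{B(y,r)}|v-c|^2\le Cr^2\sum_{B(y,Cr)}|\nabla v|^2,\tag{P}
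\end{gather}
for some $C\ge1$ and all $y\in Y$, $r>0$ and $v:Y\to\br$.

\begin{thm}[Local mixing theorem]\label{main}
Suppose that $Y$ satisfies {\rm(D)} and {\rm(P)}. There is a function $\alpha(t)\asymp V(y_0,\sqrt t)$ such that for all $\psi_1,\psi_2\in C_c(\G\ba G)$,
$$\lim_{t\to+\infty}\alpha(t)\,e^{(D-\delta)t}\int\psi_1(xa_t)\psi_2(x)\,dx=\m^{\BR_+}(\psi_1)\,\m^{\BR_-}(\psi_2).$$
\end{thm}

Here $1/\alpha(t)$ is the return probability on $Y$ of a random walk whose step distribution depends only on $\G_0$. The conjunction of (D) and (P) is a quasi-isometry invariant, and it holds for groups of polynomial growth (see \cite{CS}). Hence:

\begin{cor}\label{qi}
If $Y$ is quasi-isometric to $\z^d$, or to a nilpotent group of growth degree $d$, then the frame flow on $\G\ba G$ is locally mixing with $\alpha(t)\asymp t^{d/2}$.
\end{cor}

\begin{rmk}
In Corollary \ref{qi} the ratio $\alpha(t)/t^{d/2}$ need not converge (Remark \ref{osc}). Theorem \ref{main} also produces exponents which are not half-integers. Convex Euclidean domains satisfy (D) and (P), so a cover quasi-isometric to the planar region above a parabola has $\alpha(t)\asymp t^{3/4}$.
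\end{rmk}

\subsection{Stationary covers}
The exact asymptotic of Theorem \ref{op} survives when periodicity is replaced by stationarity. Let $Q$ be an infinite finitely generated nilpotent group of growth degree $d$, with a left-invariant word metric $d_Q$. Fix $L\ge 1$. Let $\cX$ be the compact space of all right actions $\omega$ of $\G_0$ on the \emph{set} $Q$ whose graph metric lies between $L^{-1}d_Q$ and $Ld_Q$. Such an action is transitive, so it identifies $Q$ with the coset graph of the stabilizer $\G_\omega$ of $e$. For $y\in Q$, let $\omega^y$ be the action $\omega$ as seen from $y$, that is, transported by the left translation taking $y$ to $e$. This defines a right action of $Q$ on $\cX$.

\begin{thm}\label{stat}
Let $\mathbb P$ be a $Q$-invariant ergodic probability measure on $\cX$. There is $c>0$ such that for $\mathbb P$-almost every $\omega$ and all $\psi_1,\psi_2\in C_c(\G_\omega\ba G)$,
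$$\lim_{t\to+\infty}t^{d/2}e^{(D-\delta)t}\int\psi_1(xa_t)\psi_2(x)\,dx=c\cdot \m^{\BR_+}(\psi_1)\,\m^{\BR_-}(\psi_2).$$
If $Q=\z^d$, then $c=(2\pi\sigma)^{-d/2}$, where $\sigma^d=\det(a_{ij}+a_{ji})$ for the matrix in \eqref{hom}.
\end{thm}

\begin{rmk}\label{ex}
\begin{enumerate}
\item The fixed points of $Q$ in $\cX$ come from epimorphisms $\G_0\to Q$. When $\mathbb P$ is a point mass, Theorem \ref{stat} is therefore Theorem \ref{op}, together with the nilpotent version predicted in \cite[Remark 1.9]{OP}.
\item Suppose that $\G_0$ surjects onto the free group $\la e_1,\dots,e_d,h\ra$. Colour $\z^d$ black and white by any stationary ergodic process, for example an independent or a quasi-periodic one. Let $e_i$ act by the $i$-th unit translation, and let $h$ exchange $y$ and $y+e_1$ whenever the first is black and the second is white. This gives a measure $\mathbb P$. For independent fair colours, the cover almost surely has no non-trivial deck transformation.
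\item The conclusion holds for every $\omega$ which is generic for $\mathbb P$ in the sense of \eqref{gen}. In particular, the asymptotic of Theorem \ref{op} is unchanged if the cover is reglued, within $\cX$, on a set of density zero.
\end{enumerate}
\end{rmk}

Among earlier results without periodicity, the closest we know are those of Boulanger \cite{Bou}, who estimates orbit counts of Kleinian groups through the heat kernel of the quotient, and of Dolgopyat, Sz\'asz and Varj\'u \cite{DSV} on local perturbations of the periodic Lorentz gas.

\subsection{Necessity of doubling and the Poincar\'e inequality}
Our estimates are uniform in the positions of the test functions. For $\psi\in C_c(G)$ and $y\in Y$, let $\psi^y(\G g)=\sum_{\gamma\in y}\psi(\gamma^{-1}g)$ be the copy of $\psi$ placed at $y$.

\begin{thm}\label{conv}
Let $\psi_1,\psi_2\in C_c(G)$ be non-negative, with $\m^{\BR_+}(\psi_1)>0$ and $\m^{\BR_-}(\psi_2)>0$. For a subgroup $\G<\G_0$, the following are equivalent:
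\begin{enumerate}
\item $Y$ satisfies {\rm(D)} and {\rm(P)};
\item uniformly for all large $t$ and all $y,y'\in Y$ with $d_Y(y,y')\le2\sqrt t$,
$$e^{(D-\delta)t}\int\psi_1^{y'}(xa_t)\psi_2^{y}(x)\,dx\asymp V(y,\sqrt t)^{-1}.$$
\end{enumerate}
\end{thm}

This is a frame flow analogue of the characterization of Gaussian heat kernel bounds by Grigor'yan, Saloff-Coste and Delmotte (see \cite{De}). We do not claim that (D) and (P) are necessary for the bare existence of a renormalized limit, and we do not treat base manifolds with cusps.

\subsection{Discussion of the proof}
As in \cite{OP}, we code the frame flow as a suspension over a subshift of finite type, and take Fourier transforms in time and in the holonomy. There is no Fourier transform on $Y$, so our transfer operators have coefficients in an arbitrary unitary representation of $\G_0$.

We first show that non-zero frequencies and non-trivial holonomy representations contribute no singularity, whatever the coefficients are. Near the remaining singularity, we reduce the transfer operator to a holomorphic family $\mu_z$ in the group algebra of $\G_0$. This uses a regeneration argument in the spirit of Lalley \cite{La} and of Korepanov, Kosloff and Melbourne \cite{KKM}. The element $\mu_0$ is a centered probability measure, so its generator has divergence form. For centered walks on groups, see Alexopoulos \cite{Al} and Dungey \cite{Du}.

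We estimate the walk of $\mu_0$ on $Y$ by the methods of Nash \cite{Na} and Davies \cite{Da}. We give the proofs in full, because the walk is not reversible, has unbounded range, and is not irreducible a priori. A resolvent expansion then shows that its heat kernel is the main term of the correlation function. Theorem \ref{stat} follows by stochastic two-scale convergence \cite{ZP}.

\subsection{Organization}
Section 2 describes the suspension model. Section 3 studies the transfer operators and constructs the random walk, whose heat kernel is estimated in Section 4. Theorems \ref{main}, \ref{stat} and \ref{conv} are proved in Sections 5, 6 and 7 respectively.

\section{Suspension model for the frame flow on arbitrary covers}

\subsection{Set-up and notation}
Let $M$ be the compact subgroup, centralizing $A$, with $G/M=\mathrm T^1(\tilde X)$. Let $N^+$ and $N^-$ be the expanding and contracting horospherical subgroups. For $g\in G$, let $g^\pm$ be the endpoints of the geodesic through $gM$. Let $\Lambda$ be the limit set of $\G_0$, and put $\tilde\Omega=\{g:g^\pm\in\Lambda\}$. In Hopf coordinates based at $o\in\tilde X$, with $\beta$ the Busemann function, our measures on $G$ are
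\begin{equation}\label{hopf}
e^{p_+\beta_{g^+}(o,go)+p_-\beta_{g^-}(o,go)}\,d\nu_+(g^+)\,d\nu_-(g^-)\,dr\,dm .
\end{equation}
Each pair $(p_\pm,\nu_\pm)$ is either $\delta$ with the Patterson--Sullivan measure $\nu_o$ of $\G_0$, or $D$ with the Lebesgue measure. Taking $\nu_o$ twice gives $\m^{\BMS}$, and taking Lebesgue measure twice gives $\m^{\Haar}$. Taking Lebesgue measure for $g^\pm$ only gives $\m^{\BR_\pm}$.

For $\psi_1,\psi_2\in C_c(G)$ and $\star\in\{\BMS,\Haar\}$, unfolding gives
\begin{equation}\label{unf}
\begin{aligned}
C_t^\star(y,y')&:=\int_{\G\ba G}\psi_1^{y'}(xa_t)\psi_2^y(x)\,d\m^\star(x)\\
&=\sum_{\gamma\in\G_0:\ y\gamma=y'}\int_G\psi_1(\gamma^{-1}ga_t)\psi_2(g)\,d\m^\star(g).
\end{aligned}
\end{equation}

Let $|\gamma|$ be the word length, and let $\cA$ be the algebra of all $b\in\ell^1(\G_0)$ with $\sum|b(\gamma)|e^{\kappa|\gamma|}<\infty$ for some $\kappa>0$. A family in $\cA$ is called holomorphic if it is holomorphic for one of these norms. Put $\la b\ra=\sum_\gamma b(\gamma)$. For a unitary representation $\pi$ of $\G_0$, put $\nabla v=(\pi(s)v-v)_{s\in S}$. We often write $b$ for $\pi(b)$. The representation on $\ell^2(Y)$ is $\pi(\gamma)v(y)=v(y\gamma)$, so that $b$ has kernel $b(y,y')=\sum_{y\gamma=y'}b(\gamma)$.

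\subsection{The suspension space}
We use the Markov coding of \cite[Section 2]{OP}, which is based on \cite{Bo}, but we record elements of $\G_0$ instead of their images in $\z^d$. It consists of an aperiodic subshift of finite type $(\Sigma,\sigma)$, a continuous map $\mathsf S:\Sigma\to\tilde\Omega$, and maps $\tau:\Sigma\to\br_{>0}$, $\theta:\Sigma\to M$, $f:\Sigma\to\G_0$ with
$$\mathsf S(x)a_{\tau(x)}=f(x)\,\mathsf S(\sigma x)\,\theta(x)^{-1}.$$
The rectangles are small compared with the injectivity radius, so $f(x)$ depends only on $(x_0,x_1)$. The maps $\tau$ and $\theta$ are Lipschitz functions on the one-sided shift $\Sigma^+$, for a suitable symbolic metric $d_\Sigma\le 1$. We write $\tau_n$ for the Birkhoff sums of $\tau$, put $f_n(x)=f(x)f(\sigma x)\cdots f(\sigma^{n-1}x)$, and define $\theta_n$ in the same way.

Let $\nu$ be the equilibrium state of $-\delta\tau$, and $\bar\tau=\int\tau\,d\nu$. The map $\mathsf P(\gamma,x,m,r)=\gamma\mathsf S(x)ma_r$ on $\G_0\times\Sigma\times M\times\br$ is invariant under
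$$T(\gamma,x,m,r)=(\gamma f(x),\sigma x,\theta(x)^{-1}m,r-\tau(x)).$$
Up to null sets, it identifies the quotient by $T$, with the measure $\bar\tau^{-1}d\gamma\,d\nu\,dm\,dr$, with $(G,\m^{\BMS})$. We have
\begin{equation}\label{cent}
\int\chi\circ f\,d\nu=0\qquad\text{for all }\chi\in\operatorname{Hom}(\G_0,\br).
\end{equation}
Indeed, $\chi$ is given by a closed $1$-form on $\G_0\ba\tilde X$. By the ergodic theorem, the integral is $\bar\tau$ times the $\m^{\BMS}$-average of this form. The form is odd under the flip of tangent vectors, while $\m^{\BMS}$ is flip invariant.

For $y,y'\in Y$, define a measure on $\Sigma\times\Sigma\times M\times\br$ by
$$\sN_t^{y,y'}(\Psi)=\sum_{n\ge0}\int_{\{x:\ yf_n(x)=y'\}}\Psi\big(x,\sigma^nx,\theta_n(x),t-\tau_n(x)\big)\,d\nu(x).$$
Using a partition of unity, write $\psi_i\circ\mathsf P=\sum_{n\in\z}\Psi_i\circ T^n$ with $\Psi_i$ continuous and compactly supported. Insert this in \eqref{unf}. For large $t$ the terms with $n<0$ vanish, and we get the finite sum
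\begin{equation}\label{CN}
C_t^{\BMS}(y,y')=\bar\tau^{-1}\sum_{\gamma_1,\gamma_2}\sN_t^{y\gamma_2,\,y'\gamma_1}(\Psi_{\gamma_1,\gamma_2}),
\end{equation}
where
$\Psi_{\gamma_1,\gamma_2}(x,x',m',r')=\int\Psi_1(\gamma_1,x',m'^{-1}m,r+r')\,\Psi_2(\gamma_2,x,m,r)\,dm\,dr$.

\section{Analytic properties of Ruelle operators with unitary coefficients}

This section makes no assumption on $\G$. Let $L\Phi(x)=\sum_{\sigma x'=x}\mathsf w(x')\Phi(x')$ be the normalized transfer operator of $\nu$. Thus $\mathsf w>0$ is Lipschitz, $L1=1$ and $L^*\nu=\nu$ (see \cite{PP}).

\subsection{Spectrum away from the trivial parameter}
Let $(\pi,\cH)$ be a unitary representation of $\G_0$, let $(\rho,W)$ be an irreducible unitary representation of $M$, and let $z\in\mathbb C$. On Lipschitz maps $F:\Sigma^+\to\cH\otimes W$, define
$$L_{z,\rho,\pi}F=L(U_zF),\qquad U_z(x)=e^{-z\tau(x)}\,\pi(f(x))^{-1}\otimes\rho(\theta(x))^{-1}.$$

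We use Winter's density theorem \cite[Theorem 3.14]{Wi}. It says that if $\G'$ is a Zariski dense discrete subgroup with limit set $\Lambda$, and $g\in\tilde\Omega$, then for a dense set of $c\in AM$ one can write $gc=\gamma gn_1\cdots n_k$, with $\gamma\in\G'$, $n_i\in N^+\cup N^-$ and all $gn_1\cdots n_i\in\tilde\Omega$. The next lemma assumes no invariance on the left.

\begin{lem}\label{rig}
Let $(\varrho,W)$ be an irreducible unitary representation of $AM$. Let $H:G\to W$ be measurable and not $\m^{\BMS}$-a.e.\ zero, with $H(gc)=\varrho(c)^{-1}H(g)$ for $c\in AM$. Suppose that $H$ agrees a.e.\ with a right $N^+$-invariant function $H_+$ and with a right $N^-$-invariant function $H_-$. Then $\varrho$ is trivial and $H$ is a.e.\ constant.
\end{lem}

\begin{proof}
We may take $H_\pm$ to be $AM$-equivariant. If $g^+\ne h^-$, write $h^{-1}g\in N^+c(g,h)N^-$ with $c(g,h)\in AM$. The cosets $hN^+$ and $gc(g,h)^{-1}N^-$ meet. Evaluating $H$ at their common point gives
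\begin{equation}\label{pm}
H_+(h)=\varrho(c(g,h))H_-(g)
\end{equation}
for $\nu_o\times\nu_o$-a.e.\ $(g^+,h^-)$. By Fubini's theorem, this formula provides continuous versions of $H_\pm$ over $\Lambda$. For these versions it holds whenever $g^+\neq h^-$ lie in $\Lambda$. So $H$ may be taken continuous on $\tilde\Omega$, and it is determined by its value at one point.

The representation $\varrho\otimes\bar\varrho$ factors through the compact adjoint group of $AM$, so it is algebraic. The map $c$ is rational. Fixing one variable in \eqref{pm}, we see that $H_\pm\otimes\bar H_\pm$ extends to a right $N^\pm$-invariant rational function on $G$. The two extensions agree on the Zariski dense set $\tilde\Omega$, so they coincide. They are constant, since $N^+$ and $N^-$ generate $G$. Hence the line $\mathbb CH(g)$ is $\varrho$-invariant, and $\dim W=1$.

The left $\G_0$-translates of $H$ satisfy the same hypotheses, so they are now scalar multiples of $H$. Thus $H$ is invariant under $\G'=[\G_0,\G_0]$, which is Zariski dense and has limit set $\Lambda$. By Winter's theorem $\varrho$ is trivial, and then $H$ is constant by \eqref{pm}.
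\end{proof}

\begin{lem}\label{eig}
Let $\lambda\in\br$, and let $F:\Sigma^+\to\cH\otimes W$ be continuous and non-zero, with $F\circ\sigma=U_{i\lambda}F$. Then $\lambda=0$, $\rho=1$, and $F$ is a constant $\pi$-invariant vector.
\end{lem}

\begin{proof}
We may assume that $\cH$ is separable. The function $e^{-i\lambda r}(\pi(\gamma)\otimes\rho(m)^{-1})F(x)$ is $T$-invariant. It therefore defines a function $H$ on $(G,\m^{\BMS})$ with
$$H(\gamma g\,ma_t)=e^{-i\lambda t}(\pi(\gamma)\otimes\rho(m)^{-1})H(g).$$
We apply Hopf's argument in the space of $\pi$-equivariant functions which are square integrable modulo $\G_0$. A continuous element $\phi$ of this space is uniformly continuous, as $\G_0\ba\tilde\Omega$ is compact. As $t\to\pm\infty$, the averages $t^{-1}\int_0^te^{i\lambda r}\phi(ga_r)\,dr$ converge to the projection of $\phi$ onto the eigenspace containing $H$. The convergence is in $L^2$, hence a.e.\ along a subsequence. The limit at $+\infty$ is $N^-$-invariant, and the limit at $-\infty$ is $N^+$-invariant. Since continuous elements are dense, $H$ has both invariance properties a.e. Now apply Lemma \ref{rig} to the $W$-valued functions $\la H,v\ra$, $v\in\cH$.
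\end{proof}

\begin{prop}\label{gap}
If $(\lambda,\rho)\ne(0,1)$, then $1-L_{i\lambda,\rho,\pi}$ is invertible for every $\pi$.
\end{prop}

\begin{proof}
Since $U_{i\lambda}$ is unitary and Lipschitz, we have the usual inequality
$$\|L_{i\lambda,\rho,\pi}^nF\|_{\rm Lip}\le Ce^{-cn}\|F\|_{\rm Lip}+C\|F\|_\infty .$$
So the spectral radius is at most $1$. If $1$ lies in the spectrum, it lies on its boundary. Then there are $F_k$ of norm one with $(1-L_{i\lambda,\rho,\pi})F_k\to0$, and the inequality gives $\liminf\|F_k\|_\infty>0$. The pointwise ultralimit $F$ of the $F_k$ is therefore a non-zero Lipschitz solution of $F=L(U_{i\lambda}F)$, with $\pi$ replaced by its ultrapower.

We have $|F|\le L|F|$, and both sides have the same integral. So they are equal, and $|F|$ is constant. Strict convexity of the norm now gives $F\circ\sigma=U_{i\lambda}F$, contrary to Lemma \ref{eig}.
\end{proof}

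\subsection{Reduction to a random walk}
For Lipschitz functions $\Phi,\Phi'$ on $\Sigma^+$ and $\Re z>0$, put
$$\mathsf F_z=\sum_{n\ge0}\int\Phi(x)\,\Phi'(\sigma^nx)\,e^{-z\tau_n(x)}f_n(x)\,d\nu(x)\ \in\ell^1(\G_0).$$

\begin{prop}\label{reg}
There is a holomorphic family $\mu_z\in\cA$, $|z|<z_0$, with the following properties.
\begin{enumerate}
\item $\mu:=\mu_0$ is a probability measure whose support generates the group $\G_0$. It satisfies $\sum\mu(\gamma)\chi(\gamma)=0$ for all $\chi\in\operatorname{Hom}(\G_0,\br)$. Moreover $m_0:=-\frac{d}{dz}\la\mu_z\ra|_{z=0}>0$.
\item For all $\Phi,\Phi'$ there are holomorphic $B_z,B_z',B_z''\in\cA$, $|z|<z_0$, such that
$$\pi(\mathsf F_z)=\pi(B_z)\,\pi(1-\mu_z)^{-1}\,\pi(B'_z)+\pi(B''_z)$$
whenever $\Re z>0$, $\pi$ is unitary and $\pi(1-\mu_z)$ is invertible.
\end{enumerate}
\end{prop}

\begin{proof}
Consider sums $F=\sum_\gamma F_\gamma\gamma$ with Lipschitz coefficients, with the norm $\sum e^{\kappa|\gamma|}\|F_\gamma\|_{\rm Lip}$. Let $O\subset\Sigma^+$ be the cylinder $\{x_0=1\}$, and put $\Av F=\nu(O)^{-1}\int_OF\,d\nu$. For a small $\e_0>0$, define
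$$\cL_zF=L(e^{-z\tau}F\cdot f),\qquad \cK_zF=\cL_zF-\e_0\Av(\cL_zF)\,1_O .$$
Both operators commute with left multiplication by the group algebra.

\smallskip\noindent{\bf Step 1: $\cK_z$ has spectral radius less than one.}
Let $\mathcal C_K$ be the cone of functions $\phi\ge0$ such that $\phi(x)\le e^{Kd_\Sigma(x,x')}\phi(x')$ whenever $x_0=x_0'$. For large $K$ there is $K'<K$ such that $L(1_{[ij]}\phi)\in\mathcal C_{K'}$ for every $\phi\in\mathcal C_K$ and every cylinder $[ij]$. If $\phi\in\mathcal C_{K'}$, then
$$\phi-\e_0\Av(\phi)1_O\ge(1-\e_0e^{K'})\phi ,$$
and this subtraction multiplies the Lipschitz constant of $\log\phi$ by at most $(1-\e_0e^{K'})^{-1}$. So for small $\e_0$, the operator $\cK_0$ preserves the set of $F$ with all coefficients in $\mathcal C_K$, and $\cK_0F\ge\frac12\cL_0F$ for such $F$.

Applying $\cK_0$ to such an $F$ decreases its mass $\sum_\gamma\nu(F_\gamma)$ by $\e_0\sum_\gamma\int_O(\cL_0F)_\gamma\,d\nu$. By aperiodicity there are $n_0$ and $c>0$ with $\int_OL^{n_0}\phi\,d\nu\ge c\,\nu(\phi)$ on $\mathcal C_K$. Hence $\cK_0^{n_0}$ multiplies the mass by at most $1-2^{-n_0}c\,\e_0$.

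On $\mathcal C_K$ the mass is comparable to the Lipschitz norm. Every real Lipschitz function is a difference of two elements of $\mathcal C_K$ of comparable norm, as one sees by adding a constant. So for $\kappa=0$ we have $\|\cK_0^n\|\le1/4$ for some $n$. The operator $\cK_z^n$ moves the index $\gamma$ by a bounded amount. Therefore $\|\cK_z^n\|\le1/2$ for small $\kappa\ge0$ and small $|z|$.

\smallskip\noindent{\bf Step 2: proof of (2).}
Put $H_z=(1-\cK_z)^{-1}1_O$ and $\mu_z=\e_0\Av(\cL_zH_z)$. For $\Re z>0$, the series $F=\sum_n\cL_z^n\Phi$ converges in the norm with $\kappa=0$. It satisfies $(1-\cK_z)F=\Phi+b1_O$, where $b=\e_0\Av(\cL_zF)$. Thus
$$F=(1-\cK_z)^{-1}\Phi+bH_z .$$
Applying $\e_0\Av\circ\cL_z$ gives $b(1-\mu_z)=B_z$, where $B_z=\e_0\Av(\cL_z(1-\cK_z)^{-1}\Phi)$. Since $\mathsf F_z=\nu(\Phi'F)$, we obtain (2) with $B'_z=\nu(\Phi'H_z)$ and $B''_z=\nu(\Phi'(1-\cK_z)^{-1}\Phi)$.

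\smallskip\noindent{\bf Step 3: proof of (1).}
By definition, $(1-\cL_z)H_z=(1-\mu_z)1_O$. Apply the character $\gamma\mapsto e^{q\chi(\gamma)}$, with $q$ small, and denote the images of $H_z$ and $\mu_z$ by $H_{z,q}$ and $\mu_{z,q}$. Integration gives
$$\int(1-e^{-z\tau+q\chi\circ f})H_{z,q}\,d\nu=(1-\mu_{z,q})\,\nu(O).$$
At $z=q=0$ we get $\la\mu\ra=1$. Hence $H_{0,0}$ is fixed by $L$, so it is a constant $h_0$, and $h_0\ge1$ because $H_{0,0}\ge 1_O$. Differentiating at $z=q=0$ gives $m_0=h_0\bar\tau/\nu(O)>0$. It also gives $\sum\mu(\gamma)\chi(\gamma)=0$, by \eqref{cent}.

By Step 1, $\mu\ge\e_0\sum_{n\ge1}2^{-n}\Av(\cL_0^n1_O)$. So $\mu\ge0$, and the group $\G'$ generated by $\supp\mu$ contains $f_n(x)$ whenever $x_0=x_n=1$. It follows that if $x_0=1$ and $x_n=i$, the coset $y_i=\G'f_n(x)$ depends only on $i$. The map $F(x)=\delta_{y_{x_0}}\in\ell^2(\G'\ba\G_0)$ satisfies $F\circ\sigma=\pi(f)^{-1}F$. By Lemma \ref{eig} the vector $\delta_{y_1}$ is invariant, so $\G'=\G_0$.
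\end{proof}

Set
$$\Delta=(1-\mu)/m_0,\qquad P_t=e^{-t\Delta},\qquad R(z)=(z+\Delta)^{-1}.$$
On $\ell^2(Y)$, the kernel $p_t(y,y')$ of $P_t$ is non-negative, and its row and column sums equal $1$.

\begin{lem}\label{div}
There are $c>0$ and an $S\times S$ matrix $\sa$ of real elements of $\cA$ such that, in every unitary representation,
$$\la\Delta v,v'\ra=\la\sa\nabla v,\nabla v'\ra,\qquad \Re\la\Delta v,v\ra\ge c\|\nabla v\|^2 .$$
\end{lem}

\begin{proof}
For a geodesic word $\gamma=s_1\cdots s_n$,
$$\gamma-1=\sum_i(s_i-1)+\sum_{i<j}(s_i-1)s_{i+1}\cdots s_{j-1}(s_j-1).$$
Average this against $\mu$. The first sum becomes an element of the augmentation ideal $I\subset\br\G_0$. Its class in $I/I^2\simeq\G_0^{\rm ab}\otimes\br$ vanishes by Proposition \ref{reg}(1), so it lies in $I^2=\sum_{s,s'}(s-1)\br\G_0(s'-1)$. Hence $\Delta=\sum_{s,s'}(s^{-1}-1)\sa_{ss'}(s'-1)$ with $\sa_{ss'}\in\cA$, which is the first claim. For the second, we have $2m_0\Re\la\Delta v,v\ra=\sum\mu(\gamma)\|\pi(\gamma)v-v\|^2$, and $\supp\mu$ generates $\G_0$.
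\end{proof}

The numerical range of $\Delta$ therefore lies in a sector of half-angle less than $\pi/2$. So for $z\ne0$ in a sector $\mathcal S$ of half-angle greater than $\pi/2$, and for $t>0$,
\begin{equation}\label{sect}
\begin{gathered}
\|R(z)\|\le C|z|^{-1},\qquad\|\nabla R(z)\|\le C|z|^{-1/2},\\
\|(t\Delta)^jP_t\|\le C_j,\qquad\|\nabla P_t\|\le Ct^{-1/2}.
\end{gathered}
\end{equation}
Now let $\varphi:Y\to\br$ be $\ell$-Lipschitz, with $\ell$ at most a small fixed constant $\kappa>0$. Conjugation by $e^\varphi$ changes the operators $s-1$ and $\sa_{ss'}$ on $\ell^2(Y)$ by $O(\ell)$. Lemma \ref{div} then gives
\begin{equation}\label{gaff}
\Re\la e^\varphi\Delta e^{-\varphi}v,v\ra\ge\tfrac c2\|\nabla v\|^2-C\ell^2\|v\|^2,\qquad\text{and so}\quad\|e^\varphi P_te^{-\varphi}\|\le e^{C\ell^2t}.
\end{equation}
The same estimates hold for the adjoints, because $\gamma\mapsto\mu(\gamma^{-1})$ has the same properties as $\mu$.

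\subsection{Asymptotic expansion}
An element $b\in\cA$ with $\la b\ra=0$ lies both in $\sum_s\cA(s-1)$ and in $\sum_s(s-1)\cA$. For such $b$, \eqref{sect} gives
\begin{equation}\label{zero}
\|bR(z)\|+\|R(z)b\|\le C|z|^{-1/2},\qquad\|bP_t\|+\|P_tb\|\le Ct^{-1/2}.
\end{equation}

\begin{lem}\label{exp}
Let $c_*=\nu(\Phi)\nu(\Phi')/\bar\tau$. For every unitary $\pi$, the function $\pi(\mathsf F_z-B_z'')$ extends holomorphically to all small $z\in\mathcal S$, and there it equals $c_*R(z)+O(|z|^{-1/2})$. More precisely, for every $K$ it is the sum of $c_*R(z)$, an error $O(|z|^K)$, and finitely many terms
\begin{equation}\label{term}
z^j\,b_0R(z)b_1R(z)\cdots b_kR(z)b_{k+1},\qquad b_i\in\cA,\quad j\ge k\ge0 .
\end{equation}
In each of these terms, either $j>k$ or $\la b_i\ra=0$ for some $i$.
\end{lem}

\begin{proof}
Write $1-\mu_z=m_0(z+\Delta+zE_z)$, with $E_z$ holomorphic and $\la E_0\ra=0$. By \eqref{sect} and \eqref{zero}, $\|zE_zR(z)\|\le C|z|^{1/2}$. So for small $z\in\mathcal S$,
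$$(1-\mu_z)^{-1}=m_0^{-1}R(z)\sum_{k\ge0}(-zE_zR(z))^k .$$
Insert this in Proposition \ref{reg}(2). Truncate the series and the Taylor series of $B_z$, $E_z$ and $B'_z$. Finally, split each of $B_0$ and $B_0'$ into a scalar and an element of sum zero. This gives both expansions, with $c_*=\la B_0\ra\la B_0'\ra/m_0$.

To identify this constant, take $\pi$ trivial. Then $R(z)=1/z$, so $c_*$ is the residue of $\la\mathsf F_z\ra$ at $0$. The residue is $\nu(\Phi)\nu(\Phi')/\bar\tau$, because the leading eigenvalue of $L(e^{-z\tau}\cdot)$ is $1-z\bar\tau+O(z^2)$.
\end{proof}

\section{Heat kernel estimates on the coset graph}

In this section $Y$ satisfies (D) and (P). Every statement also holds for the transposed kernel. By (D), there is $n$ such that
$$V(y,r')\le C\Big(1+\frac{r'+d_Y(y,y')}r\Big)^nV(y',r)\qquad\text{for all }y,y',r,r'.$$
In particular, $Y$ has uniformly polynomial growth.

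\subsection{Upper bounds}

\begin{prop}\label{up}
For $t\ge1$, we have $\|e^{\kappa d_Y(\cdot,y)/\sqrt t}p_t(\cdot,y)\|_2^2\le C/V(y,\sqrt t)$. Consequently,
\begin{equation}\label{tail}
p_t(y,y')\le \frac{C}{V(y,\sqrt t)},\qquad\sum_{y':\,d_Y(y,y')>K\sqrt t}p_t(y,y')\le Ce^{-cK}.
\end{equation}
\end{prop}

\begin{proof}
Put $u_t=p_t(\cdot,y)$ and $J(t)=V(y,\sqrt t)\|e^{\kappa d_Y(\cdot,y)/\sqrt t}u_t\|_2^2$. By \eqref{gaff}, $J$ is bounded on $[1,4]$. Let $r=\sqrt t$ and $B=B(y,Kr)$. Outside $B$, the weight for time $4t$ is at most $e^{-\kappa K/2}$ times the weight for time $t$. By \eqref{gaff}, this region contributes at most $Ce^{-\kappa K}J(t)$ to $J(4t)$.

Cover $B$ by the balls of radius $\e r$ centered at a maximal $\e r$-separated subset of $B$. Their dilates by the constant in (P) have bounded overlap, and each ball has at least $c_{\e,K}V(y,r)$ points. Apply (P) on each ball, and use $\|u_{4t}\|_1=1$ and \eqref{sect}. This gives
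$$\sum_Bu_{4t}^2\le C\e^2r^2\|\nabla u_{4t}\|_2^2+\frac{C_{\e,K}}{V(y,r)}\le C\e^2\|u_t\|_2^2+\frac{C_{\e,K}}{V(y,r)}.$$
Hence
$$J(4t)\le C(e^{-\kappa K}+\e^2e^{\kappa K})J(t)+C_{\e,K}.$$
Choose $K$ large and then $\e$ small, so that the coefficient of $J(t)$ is at most $1/2$. Then $J$ is bounded. The bounds \eqref{tail} follow from the Cauchy--Schwarz inequality, the semigroup property and (D).
\end{proof}

\subsection{Lower bounds}
Consider the weight $\eta=e^{-d_Y(\cdot,y)/r}$, with $r$ large. We have $|\nabla\eta|\le C\eta/r$, and $\sa$ has an exponential moment. So Lemma \ref{div} gives, for bounded $w$,
\begin{equation}\label{wt}
|\la\Delta w,\eta\ra|\le Cr^{-1}\sum\eta|\nabla w| .
\end{equation}
This inequality is valid on any coset graph of polynomial growth.

\begin{lem}\label{irr}
There is a finite subset $\mathsf E$ of the semigroup generated by $\supp\mu$ such that $ys\in y\mathsf E$ for all $y\in Y$ and $s\in S$.
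\end{lem}

\begin{proof}
Suppose not. Then there are $s\in S$ and $y_k\in Y$ such that, for each $\gamma$ in the semigroup, $y_ks\ne y_k\gamma$ for all large $k$. Along a subsequence, the stabilizers of $y_k$ converge pointwise to a subgroup, whose coset graph $(Y',y)$ has polynomial growth. The semigroup orbit $Z$ of $y$ in $Y'$ is non-empty and does not contain $ys$.

Since $Z\gamma\subset Z$ for $\gamma\in\supp\mu$, we have
$$-m_0\Delta1_Z=\sum_\gamma\mu(\gamma)\,|\pi(\gamma)1_Z-1_Z| .$$
As $\supp\mu$ generates $\G_0$, it follows that $-\la\Delta1_Z,\eta\ra\ge c\sum\eta|\nabla1_Z|$, with $c$ independent of $r$. For large $r$, \eqref{wt} forces $\nabla1_Z=0$. So $Z=Y'$, a contradiction.
\end{proof}

By the lemma, the two ends of any edge are joined, in either order, by boundedly many steps from a fixed finite subset of $\supp\mu$. Taking the path from the end where $w$ is smaller, we obtain
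\begin{equation}\label{pos}
\sum\eta|\nabla w|^2\le C\sum_\gamma\mu(\gamma)\sum\eta\cdot(\pi(\gamma)w-w)_+^2 .
\end{equation}

\begin{prop}\label{low}
For each $K$ there is $c_K>0$ such that $p_t(y,y')\ge c_K/V(y,\sqrt t)$ whenever $t\ge1$ and $d_Y(y,y')\le K\sqrt t$.
\end{prop}

\begin{proof}
For bounded $t$ this follows from Lemma \ref{irr}. For large $t$, put $r=\sqrt t$ and $V=V(y,r)$. Let $u_q=p_q(\cdot,y)$ and $w_q=\log(1+e^\ell Vu_q)$, where $\ell\geq1$ will be chosen large. With $\zeta_\gamma=\pi(\gamma)w_q-w_q$, the equation $\partial_qu_q=-\Delta u_q$ becomes
$$\partial_qw_q=m_0^{-1}\sum_\gamma\mu(\gamma)(e^{\zeta_\gamma}-1-\zeta_\gamma)-\Delta w_q .$$
We have $e^\zeta-1-\zeta\ge\zeta_+^2/2$ and $\sum\eta\le CV$. So \eqref{wt} and \eqref{pos} give
$$\partial_q\la w_q,\eta\ra\ge c\sum\eta|\nabla w_q|^2-CV/t .$$
Since $0\le w_q\le\ell+Vu_q$, we have $0\le\la w_q,\eta\ra\le C\ell V$. Integrating over $[0,t]$, we find that
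$$t\sum\eta|\nabla w_q|^2\le C\ell V$$
for all $q\in[t/3,2t/3]$ outside a set of measure $t/10$.

Fix such a $q$. Let $B=B(y,K'r)$, with $K'\ge K+1$ so large that $\sum_Bu_q\ge1/2$. From now on the constants depend on $K'$ but not on $\ell$. By (P), there is $\bar w$ with $\sum_B|w_q-\bar w|^2\le C\ell V$. The set where $u_q\ge1/(4|B|)$ carries mass at least $1/4$ in $B$, so it has at least $cV$ points of $B$, by Proposition \ref{up}. On this set $w_q\ge\ell-C$. Hence $\bar w\ge\ell-C\sqrt\ell$. For large $\ell$ it follows that $w_q\ge1$, and so $u_q\ge e^{-\ell}/V$, at all but $CV/\ell$ points of $B$.

Apply this conclusion to $p_q(\cdot,y')$ and, for the transposed walk, to $p_{t-q}(y,\cdot)$. Some $q$ is admissible for both. For large $\ell$, both functions are at least $ce^{-\ell}/V$ on a common half of $B(y,r)$. Their inner product is $p_t(y,y')$, which proves the claim.
\end{proof}

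\begin{prop}\label{hol}
There is $\vartheta\in(0,1)$ such that $\|p_t(y,\cdot)-p_t(y',\cdot)\|_1\le C(d_Y(y,y')/\sqrt t)^\vartheta$ for all $t>0$.
\end{prop}

\begin{proof}
Let $\mathsf h(t,r)\le2$ be the supremum of the left side over all pairs with $d_Y(y,y')\le r$. It is subadditive in the integer $r$ and non-increasing in $t$. Let $d_Y(y,y')\le r$. By Proposition \ref{low}, there is a coupling $(X,X')$ of $p_{r^2}(y,\cdot)$ and $p_{r^2}(y',\cdot)$ in which $X=X'$ with probability at least $c$. For a large integer $K$, \eqref{tail} gives $\mathbb E\lceil d_Y(X,X')/(Kr)\rceil\le1-c/2$. Therefore
$$\mathsf h(t+r^2,r)\le(1-c/2)\,\mathsf h(t,Kr).$$
By iteration, $\mathsf h(t,r)\le2(1-c/2)^j$ whenever $K^{2j}r^2\le t$.
\end{proof}

\subsection{Iterated kernels}
For $b_0,\dots,b_{k+1}\in\cA$, the operator $b_0R(z)b_1\cdots R(z)b_{k+1}$ is the Laplace transform of
$$\mathsf W(t)=t^k\int_{q_0+\dots+q_k=1,\ q_i\ge0}b_0P_{tq_0}b_1\cdots b_kP_{tq_k}b_{k+1}\,dq .$$

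\begin{lem}\label{iter}
For $j\ge0$, $\e>0$ and large $t$, uniformly in $y$ and $y'$,
$$|\partial_t^j\mathsf W(t)(y,y')|\le Ct^{k-j+\e}/V(y,\sqrt t).$$
If $\la b_i\ra=0$ for some $i$, the right side may be multiplied by $t^{-\vartheta/2}$.
\end{lem}

\begin{proof}
The operator $t^{j-k}\partial_t^j\mathsf W$ is a linear combination of integrals of products $b_0G_0b_1\cdots G_kb_{k+1}$, where $G_i=(t_i\Delta)^{j_i}P_{t_i}$ and $t_i=tq_i$. Let $\|\cdot\|_{\rm row}$ and $\|\cdot\|_{\rm col}$ denote the supremum of the $\ell^1$-norms of the rows and of the columns. Both are submultiplicative.

For $t_i\le2$, both norms of $G_i$ are bounded. For $t_i>2$, \eqref{sect} and Proposition \ref{up} give $\|G_i(y,\cdot)\|_2^2\le C/V(y,\sqrt{t_i})$. By \eqref{tail}, the $\ell^1$-mass of this row beyond distance $t^\e\sqrt{t_i}$ decays faster than every power of $t$. So $\|G_i\|_{\rm row}\le Ct^{n\e}$ by the Cauchy--Schwarz inequality and (D). The same bound holds for $\|G_i\|_{\rm col}$.

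Choose $l$ with $t_l\ge t/(k+1)$, and factor $G_l=G'P_{t_l/3}G''$, where $G'$ and $G''$ are multiples of operators of the same form. The whole product becomes $K_1P_{t_l/3}K_2$. By \eqref{tail}, its $(y,y')$ entry is at most
$$C\|K_2\|_{\rm col}\sum_{y''}|K_1(y,y'')|\,/\,V(y'',\sqrt t).$$
Up to an error smaller than every power of $t$, only points $y''$ within distance $Ct^{1/2+\e}$ of $y$ contribute. Using (D), we get the bound $Ct^{C\e}/V(y,\sqrt t)$. This is the first claim, as $\e$ is arbitrary.

Suppose that $\la b_i\ra=0$. By Proposition \ref{hol} and its transpose, $\|b_iP_q\|_{\rm row}$ and $\|P_qb_i\|_{\rm col}$ are at most $Cq^{-\vartheta/2}$. If $b_i$ occurs in $K_1$, use the first bound with half of the semigroup factor which follows it. If it occurs in $K_2$, use the second bound with half of the factor which precedes it. We gain $(tq_{i'})^{-\vartheta/2}$ for some $i'$, and $q_{i'}^{-\vartheta/2}$ is integrable on the simplex.
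\end{proof}

\section{Local mixing and matrix coefficients for local functions}

We continue to assume (D) and (P). We write $o(V^{-1})$ for a quantity whose product with $V(y,\sqrt t)$ tends to $0$ as $t\to\infty$, uniformly in $y,y'\in Y$. A sufficiently negative power of $t$ is $o(V^{-1})$. By Lemma \ref{iter} with $k=j=0$, moving $y$ and $y'$ by fixed elements of $\G_0$ changes $p_t(y,y')$ by $o(V^{-1})$.

\subsection{Correlation functions for the BMS measure}
Let $\mathsf L=\bar\tau^{-1}\nu\times\nu\times dm\times dr$.

\begin{prop}\label{llt}
For every $\Psi\in C_c(\Sigma\times\Sigma\times M\times\br)$,
$$\sN_t^{y,y'}(\Psi)=p_t(y,y')\,\mathsf L(\Psi)+o(V^{-1}).$$
\end{prop}

\begin{proof}
\noindent{\bf Step 1.} We first prove the formula for
$$\Psi=\Phi(x)\,\Phi'(x')\,\la\rho(m)^{-1}w,w'\ra\,u(r),$$
where $\Phi$ and $\Phi'$ are Lipschitz on $\Sigma^+$ and $\hat u\in C_c^\infty(\br)$. By Fourier inversion,
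\begin{equation}\label{inv}
\sN_t^{y,y'}(\Psi)=\lim_{\e\downarrow0}\frac1{2\pi}\int e^{i\lambda t}\,\hat u(\lambda)\,\mathsf G(\e+i\lambda)\,d\lambda,
\end{equation}
where, with $\pi$ the representation on $\ell^2(Y)$,
$$\mathsf G(z)=\int\Phi'\,\big\la(1-L_{z,\rho,\pi})^{-1}(\Phi\,\delta_y\otimes w),\ \delta_{y'}\otimes w'\big\ra\,d\nu .$$

Suppose that $\rho\ne1$, or that $\hat u$ vanishes near $0$. By Proposition \ref{gap}, $\mathsf G$ is holomorphic near $i\supp\hat u$, with bounds uniform in $y$ and $y'$. So \eqref{inv} decays faster than every power of $t$. In this case $\mathsf L(\Psi)=0$, and the formula holds.

We may thus assume that $\rho=1$, that $w=w'=1$, and that $\hat u$ has small support. Then $\mathsf G(z)=\mathsf F_z(y,y')$, and we apply Lemma \ref{exp} with $K$ large. The error term is holomorphic in the sector. By Cauchy's estimates, its restriction to the imaginary axis is of class $C^{K-1}$. So it contributes $O(t^{1-K})$ to \eqref{inv}, and so does $B_z''$.

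A term \eqref{term} is the Laplace transform of the distribution $\partial^j(\mathsf W1_{[0,\infty)})$. Up to boundary terms which decay rapidly in $t$, it contributes
$$\int_0^\infty u(t-r)\,\partial_r^j\mathsf W(r)(y,y')\,dr .$$
This is $o(V^{-1})$ by Lemma \ref{iter}, since $j>k$ or some $b_i$ has sum zero. The main term contributes $c_*\int_0^\infty u(t-r)p_r(y,y')\,dr$. By Lemma \ref{iter} with $k=0$ and $j=1$, this equals $c_*\,p_t(y,y')\int u+o(V^{-1})$, as required.

\smallskip\noindent{\bf Step 2.} Let $\Psi\in C_c(\Sigma^+\times\Sigma^+\times M\times\br)$. By \eqref{tail}, it suffices to consider sequences $(t,y,y')$ with $t\to\infty$ along which $V(y,\sqrt t)p_t(y,y')$ has a finite limit $\varpi$. Fix $u_0>0$ with $\hat u_0\in C_c^\infty$, and apply Step 1 to $u=u_0e^{i\lambda r}$ for all $\lambda$. By L\'evy's continuity theorem, the finite positive measures $V(y,\sqrt t)\,u_0(r)\,\sN_t^{y,y'}$ are tight. By the Peter--Weyl and Stone--Weierstrass theorems, they converge weakly to $\varpi u_0\mathsf L$. This proves the formula for $\Psi$. It also shows that the measures $V(y,\sqrt t)\sN_t^{y,y'}$ are uniformly bounded on compact sets.

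\smallskip\noindent{\bf Step 3.} By this boundedness, it remains to treat functions $\Psi$ which depend only on the coordinates of $x$ and $x'$ of index at least $-k$. Substitute $x=\sigma^k\tilde x$. Then
$$f_n(x)=f_k(\tilde x)^{-1}f_n(\tilde x)f_k(\sigma^n\tilde x),$$
and similarly for $\theta_n$ and $\tau_n$. Split the integral according to the values $\gamma=f_k(\tilde x)$ and $\gamma'=f_k(\sigma^n\tilde x)$. This writes $\sN_t^{y,y'}(\Psi)$ as a finite sum of terms $\sN_t^{y\gamma^{-1},\,y'\gamma'^{-1}}(\tilde\Psi_{\gamma,\gamma'})$. Each $\tilde\Psi_{\gamma,\gamma'}$ is as in Step 2, and $\sum\mathsf L(\tilde\Psi_{\gamma,\gamma'})=\mathsf L(\Psi)$. The formula follows.
\end{proof}

Inserting Proposition \ref{llt} in \eqref{CN}, we obtain:

\begin{thm}\label{bms}
For all $\psi_1,\psi_2\in C_c(G)$,
$$C_t^{\BMS}(y,y')=p_t(y,y')\,\m^{\BMS}(\psi_1)\,\m^{\BMS}(\psi_2)+o(V^{-1}).$$
\end{thm}

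\subsection{Correlation functions for the Haar measure}
The passage from the BMS measure to the Haar measure goes back to Roblin \cite{Ro}; see also \cite{OP} and \cite{ELO}. We include a version which is uniform in $y$ and $y'$.

Let $\star\in\{\BMS,\Haar\}$, and let $(p,\nu_\star)$ be the corresponding pair in \eqref{hopf}. Define measures on $N^\pm$ by
$$d\lambda_g^\pm(n)=e^{p\beta_{(gn)^\pm}(o,gno)}\,d\nu_\star((gn)^\pm).$$
For $\psi\in C_c(G)$, put $I^\pm_\star\psi(g)=\int\psi(gn)\,d\lambda^\pm_g(n)$. This is a continuous, compactly supported function on $G/N^\pm$.

\begin{lem}\label{loc}
As $t\to+\infty$, uniformly for $\gamma=h_2a_th_1^{-1}\in\G_0$ with $h_1,h_2$ in a compact set,
$$e^{pt}\int_G\psi_1(\gamma^{-1}ga_t)\psi_2(g)\,d\m^\star(g)=\int_{AM}I_\star^+\psi_1(h_1c)\,I_\star^-\psi_2(h_2c)\,dc+o(1).$$
\end{lem}

\begin{proof}
On the support of the integrand, both $h_2^{-1}g$ and $a_{-t}h_2^{-1}ga_t$ are bounded. So for large $t$ we can write $g=h_2n^+cn^-$, with $n^\pm\in N^\pm$ and $c=a_rm\in AM$, where $n'=a_{-t}n^+a_t$, $c$ and $n^-$ are bounded. By \eqref{hopf},
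$$d\m^\star=d\lambda^-_{h_2n^+c}(n^-)\,e^{pr}dc\,d\lambda^+_{h_2}(n^+).$$
Since $h_2a_t=\gamma h_1$, conformality gives $d\lambda^+_{h_2}(n^+)=e^{-pt}d\lambda^+_{h_1}(n')$. Moreover $\gamma^{-1}ga_t=h_1n'c\,(a_{-t}n^-a_t)$, and both $a_{-t}n^-a_t$ and $n^+$ tend to $e$. So up to $o(1)$, the left side equals
$$\int_{AM}\Big(\int\psi_1(h_1n'c)\,e^{pr}d\lambda^+_{h_1}(n')\Big)I^-_\star\psi_2(h_2c)\,dc .$$
The inner integral is $I^+_\star\psi_1(h_1c)$.
\end{proof}

Let $\mathsf K\subset G$ be compact. There is a non-negative $\phi\in C_c(G)$ such that the $\BMS$ integral on the right side of Lemma \ref{loc}, with $\psi_1=\psi_2=\phi$, is at least $2$ for all $h_1,h_2\in\mathsf K$. Hence for large $t$, and for an arbitrary subgroup $\G$,
\begin{equation}\label{count}
\#\{\gamma\in\G_0\cap\mathsf Ka_t\mathsf K^{-1}:y\gamma=y'\}\le e^{\delta t}\,C_t^{\BMS}(y,y')\big|_{\psi_1=\psi_2=\phi}.
\end{equation}

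\begin{thm}\label{haar}
For all $\psi_1,\psi_2\in C_c(G)$,
$$e^{(D-\delta)t}C_t^{\Haar}(y,y')=p_t(y,y')\,\m^{\BR_+}(\psi_1)\,\m^{\BR_-}(\psi_2)+o(V^{-1}).$$
\end{thm}

\begin{proof}
Choose $\phi\in C_c(G)$ with $I^\pm_{\BMS}\phi>0$ on the supports of $\psi_1$ and $\psi_2$, and put
$$\psi_1'=\phi\,\frac{I^+_{\Haar}\psi_1}{I^+_{\BMS}\phi},\qquad \psi_2'=\phi\,\frac{I^-_{\Haar}\psi_2}{I^-_{\BMS}\phi}.$$
Then $I^+_{\BMS}\psi'_1=I^+_{\Haar}\psi_1$ and $I^-_{\BMS}\psi_2'=I^-_{\Haar}\psi_2$. By \eqref{hopf}, it follows that $\m^{\BMS}(\psi_1')=\m^{\BR_+}(\psi_1)$ and $\m^{\BMS}(\psi_2')=\m^{\BR_-}(\psi_2)$.

Compare the sum \eqref{unf} for $e^{Dt}C_t^{\Haar}$ and $(\psi_1,\psi_2)$ with the sum for $e^{\delta t}C_t^{\BMS}$ and $(\psi_1',\psi_2')$. In both, only elements of $\mathsf Ka_t\mathsf K^{-1}$ contribute, for a fixed compact set $\mathsf K$. By Lemma \ref{loc}, corresponding terms differ by $o(1)$. By \eqref{count}, Theorem \ref{bms} and \eqref{tail}, there are $O(e^{\delta t}/V(y,\sqrt t))$ such terms. The claim now follows from Theorem \ref{bms}.
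\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Put $\alpha(t)=1/p_t(y_0,y_0)$. By Propositions \ref{up} and \ref{low}, $\alpha(t)\asymp V(y_0,\sqrt t)$. Every function in $C_c(\G\ba G)$ has the form $\psi^{y_0}$, and $\psi^{y_0}$ has the same Burger--Roblin integrals as $\psi$. Apply Theorem \ref{haar} with $y=y'=y_0$.
\end{proof}

\section{Local mixing on stationary covers}

We use the notation of Theorem \ref{stat}. Every $\omega\in\cX$ satisfies (D) and (P), with $V(y,r)\asymp r^d$ for $r\ge1$. We write $yg$ for the product in $Q$, and $y\cdot\gamma$ for the action $\omega$.

Put $\mathsf c(\omega,\gamma)=e\cdot\gamma$, so that $y\cdot\gamma=y\,\mathsf c(\omega^y,\gamma)$. The formula $\omega\cdot\gamma=\omega^{\mathsf c(\omega,\gamma)}$ defines a right action of $\G_0$ on $\cX$ by homeomorphisms, and $\omega^y\cdot\gamma=\omega^{y\cdot\gamma}$. Each $\gamma$ acts piecewise by elements of $Q$, so it preserves $\mathbb P$. Thus Lemma \ref{div} applies to the representation of $\G_0$ on $L^2(\mathbb P)$.

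\subsection{Rescaling}
Let $g\mapsto(g_i)$ be the map from $Q$ to $Q^{\rm ab}\otimes\br$, written in a basis. Let $Q_\infty$ be the graded Lie group associated with $Q$, and let $X_i$ be the corresponding left-invariant horizontal vector fields. Dilation in exponential coordinates gives maps $\delta_\e:Q\to Q_\infty$ with the following standard properties (\cite{Pa}, \cite{Br}).
\begin{enumerate}
\item[(a)] The measures $\e^d\sum_y\delta_{\delta_\e y}$ converge to a Haar measure $d\xi$ as $\e\to0$.
\item[(b)] For $\phi\in C_c^\infty(Q_\infty)$ and $g\in Q$, uniformly in $y$,
$$\e^{-1}\big(\phi(\delta_\e(yg))-\phi(\delta_\e y)\big)=\sum_ig_iX_i\phi(\delta_\e y)+o(1).$$
\item[(c)] The points $\delta_\e y$ stay bounded if and only if $\e\,d_Q(e,y)$ does. In that case, $\delta_\e y$ and $\delta_\e y'$ approach each other if and only if $\e\,d_Q(y,y')\to0$.
\end{enumerate}
Call $\omega$ \emph{generic} if, for all $\phi\in C_c(Q_\infty)$ and $\Phi\in C(\cX)$,
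\begin{equation}\label{gen}
\lim_{\e\to0}\e^d\sum_y\phi(\delta_\e y)\Phi(\omega^y)=\int\phi\,d\xi\int\Phi\,d\mathbb P .
\end{equation}
Almost every $\omega$ is generic. Indeed, \eqref{gen} is clear for constants and for bounded coboundaries, which span a dense subspace of $L^1(\mathbb P)$ by ergodicity. It extends a.e.\ to each $\Phi$ by the maximal inequality for doubling balls \cite{Ca}, and $C(\cX)$ is separable.

We also use Guichardet's theorem \cite{Gu}: in a unitary representation of a nilpotent group with no non-zero invariant vector, every $1$-cocycle is a pointwise limit of coboundaries.

Let $\mathcal P$ be the closure of $\nabla L^2(\mathbb P)$ in $L^2(\mathbb P)^S$, and let $\mathbf c_i=(\mathsf c(\cdot,s)_i)_{s\in S}\in L^2(\mathbb P)^S$. By Lemma \ref{div} and the Lax--Milgram theorem, there is a unique $w_i\in\mathcal P$ with $\sa(\mathbf c_i+w_i)\perp\mathcal P$. Put
\begin{equation}\label{hom}
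a_{ij}=\la\sa(\mathbf c_i+w_i),\mathbf c_j\ra=\la\sa(\mathbf c_i+w_i),\mathbf c_j+w_j\ra .
\end{equation}
For generic $\omega$, apply the inequality of Lemma \ref{div} on $\ell^2(Q)$ to the function $\phi(\delta_\e y)+\e\sum_iX_i\phi(\delta_\e y)\Phi_i(\omega^y)$, where $\phi\in C_c^\infty$ and $\Phi_i\in C(\cX)$. Let $\e\to0$, and then let $\nabla\Phi_i\to w_i$. We obtain
\begin{equation}\label{ell}
\int\sum_{i,j}a_{ij}X_i\phi\,X_j\phi\,d\xi\ge c\int\Big\|\sum_i(\mathbf c_i+w_i)X_i\phi\Big\|^2d\xi\ge0 .
\end{equation}

\subsection{The scaling limit}
Since $\alpha(t)=1/p_t(e,e)$, Theorem \ref{stat} follows from Theorem \ref{main} and the next result.

\begin{thm}\label{homog}
There is $c>0$ such that $t^{d/2}p_t(e,e)\to c$ for every generic $\omega$. If $Q=\z^d$, then $c=(2\pi)^{-d/2}\det(a_{ij}+a_{ji})^{-1/2}$.
\end{thm}

\begin{proof}
\noindent{\bf Step 1: compactness.}
Put $u_\e(t,y)=\e^{-d}p_{t/\e^2}(y,e)$. By Propositions \ref{up} and \ref{hol} and by \eqref{sect}, these functions are bounded and equicontinuous at the scale $1/\e$, for $t$ in compact subsets of $(0,\infty)$. So along a subsequence, $u_\e(t,y)-u(t,\delta_\e y)\to0$ locally uniformly, for some continuous function $u$. By \eqref{tail}, the $u(t,\cdot)$ are bounded probability densities which converge to the point mass at $e$ as $t\to0$.

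For $g\in Q$, put $G_\e^g(t,y)=\e^{-1}(u_\e(t,yg)-u_\e(t,y))$. The graph metric is comparable to $d_Q$, so \eqref{sect} and Proposition \ref{up} give
$$\e^d\sum_y|G^g_\e(t,y)|^2\le C_g\,t^{-1-d/2}\qquad(t\ge2\e^2).$$
By \eqref{gen} and weak compactness, along a further subsequence each $G_\e^g$ has a two-scale limit $G^g$. This is a function on $(0,\infty)\times Q_\infty\times\cX$, square integrable for $t$ in compact sets, such that
$$\e^d\int\sum_yG^g_\e(t,y)\,\phi(t,\delta_\e y)\,\Phi(\omega^y)\,dt\longrightarrow\int G^g\phi\,\Phi\;dt\,d\xi\,d\mathbb P$$
for all $\phi\in C_c$ and $\Phi\in C(\cX)$. A change of variable shows that two-scale limits commute with the right actions of $Q$ and of $\ell^1(\G_0)$. They also commute with multiplication by continuous functions of $\omega^y$.

\smallskip\noindent{\bf Step 2: the limit equation.}
For a.e.\ $(t,\xi)$, the map $g\mapsto G^g(t,\xi,\cdot)$ is a cocycle of $Q$ with values in $L^2(\mathbb P)$. Summation by parts and (b) show that its mean is $\sum_ig_iX_iu$, so $X_iu$ is square integrable. By Guichardet's theorem, the mean-zero part of the cocycle is a limit of coboundaries.

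The $s$-component of $\e^{-1}\nabla u_\e$ at $y$ is $G_\e^{\mathsf c(\omega^y,s)}(t,y)$. Also, $\mathsf c(\cdot,s)$ is continuous and takes finitely many values. Hence the two-scale limit of $\e^{-1}\nabla u_\e$ is $\sum_i\mathbf c_iX_iu+w$, with $w(t,\xi)\in\mathcal P$.

By Lemma \ref{div}, for test functions $v$ we have
$$\e^d\int\la u_\e,\partial_tv\ra\,dt=\e^d\int\la\sa\,\e^{-1}\nabla u_\e,\ \e^{-1}\nabla v\ra\,dt .$$
Take $v=\e\phi(t,\delta_\e y)\Phi(\omega^y)$ with $\phi\in C_c^\infty$. In the limit we get $\sa(\sum_i\mathbf c_iX_iu+w)\perp\mathcal P$ a.e., and so $w=\sum_iw_iX_iu$. Now take $v=\phi(t,\delta_\e y)$. By (b),
$$\int u\,\partial_t\phi\,dt\,d\xi=\int\sum_{i,j}a_{ij}X_iu\,X_j\phi\,dt\,d\xi .$$
Thus $u$ is a weak solution of $\partial_tu=\sum a_{ij}X_jX_iu$.

\smallskip\noindent{\bf Step 3: uniqueness.}
Let $u$ and $\tilde u$ be two such limits, possibly for different generic points. For $\phi\in C_c^\infty(Q_\infty)$, the convolution $v=\phi*(u-\tilde u)$ is again a weak solution, because the $X_i$ are left-invariant. Both $v$ and $X_iv$ are square integrable locally in $t$. By \eqref{ell}, $\|v(t)\|_2$ is non-increasing. It tends to $0$ as $t\to0$, so $v=0$, and hence $u=\tilde u$.

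Taking $\e=t^{-1/2}$, we conclude that $t^{d/2}p_t(e,e)\to c:=u(1,e)$. This constant is positive by Proposition \ref{low}. For $Q=\z^d$, the bounded density $u(1,\cdot)$ is the centered Gaussian with covariance $(a_{ij}+a_{ji})$.
\end{proof}

\begin{rmk}\label{osc}
Some hypothesis like stationarity is needed for an exact constant. Take $d=1$ in Remark \ref{ex}(2), with $S$ containing lifts of $e_1$ and $h$. Divide $\z$ into blocks of length $K$. Let $h$ exchange the two endpoints of each block in a chosen set of blocks, and fix all other points.

If all blocks are chosen, a period is crossed by two edges. So $\|\mathbf c_1+w_1\|^2\ge K/2$, and $a_{11}\ge cK$ by \eqref{ell}. For large $K$, the constant in Theorem \ref{homog} therefore differs from the constant for the empty choice.

A finite modification of either choice remains generic, and $p_t(e,e)$ is continuous in $\omega$ for fixed $t$. So we may alternate inductively between the two choices on rapidly growing annuli. The result is a cover quasi-isometric to $\z$ for which $\alpha(t)/\sqrt t$ has no limit.
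\end{rmk}

\section{Necessity of doubling and the Poincar\'e inequality}

In Theorem \ref{conv}, (1) implies (2) by Theorem \ref{haar} and Propositions \ref{up} and \ref{low}. We prove the converse, using only the lower bound in (2). We may use Sections 2 and 3, Lemma \ref{loc} and \eqref{count}, all of which hold for arbitrary $\G$.

\subsection{Doubling}
Fix $u_0>0$ with $\hat u_0\in C_c^\infty$ supported near $0$. Let $\sN_t$ be the operator with kernel $\sN_t^{y,y'}(u_0)$. By Lemma \ref{loc}, \eqref{count} and \eqref{CN}, there is a finite set $\mathsf E\subset\G_0$ such that for large $t$ and $d_Y(y,y')\le2\sqrt t$,
\begin{equation}\label{nl}
\frac c{V(y,\sqrt t)}\le\sum_{\gamma,\gamma'\in\mathsf E}\sN_t(y\gamma,y'\gamma').
\end{equation}
The row sums of $\sN_t$ are bounded, because $\inf\tau>0$. Summing \eqref{nl} over $y'\in B(y,2\sqrt t)$ gives (D) for large radii. For bounded radii, (D) holds because $Y$ has bounded degree.

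\subsection{A capacity estimate}
Apply Lemma \ref{exp} with $\Phi=\Phi'=1$. The difference $\mathsf F_z-R(z)/\bar\tau$ is $O(|z|^{-1/2})$, and by Cauchy's estimates its derivative on the imaginary axis is $O(|z|^{-3/2})$. In \eqref{inv}, split the integral of this difference at $|\lambda|=1/t$, and integrate the outer part by parts. Together with \eqref{sect} and \eqref{zero}, this gives
$$\pi(\gamma)\,\sN_t\,\pi(\gamma')^{-1}=\bar\tau^{-1}\hat u_0(0)P_t+O(t^{-1/2})$$
in operator norm, for $\gamma,\gamma'\in\mathsf E$.

Fix $\e>0$. Let $t=r^2$ and $V=V(y,r)$, and let $U,U'\subset B(y,r)$ each have at least $\e V$ points. For large $r$, \eqref{nl} and (D) now give
\begin{equation}\label{cross}
\la P_t1_{U'},1_U\ra\ge c\,\e^2V-Cr^{-1}V\ge c_\e V .
\end{equation}
We claim that there is $K=K(\e)$ such that, if $0\le v\le1$ with $v=0$ on $U$ and $v=1$ on $U'$, then
\begin{equation}\label{cap}
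r^2\sum_{B(y,3Kr)}|\nabla v|^2\ge c'_\e V .
\end{equation}

For bounded $r\ge1$ this holds because balls are connected. For large $r$, let $\eta$ be a $1/(Kr)$-Lipschitz cut-off which equals $1$ on $B(y,Kr)$ and vanishes outside $B(y,2Kr)$. Put $\varphi=d_Y(\cdot,y)/r$. Integrating the first inequality of \eqref{gaff} along $e^\varphi P_q^*1_U$ gives
$$\int_0^t\|e^\varphi\nabla P_q^*1_U\|^2\,dq\le CV .$$
We have $\eta v\ge1_{U'}$, and $\eta v=0$ on $U$. So \eqref{cross} and Lemma \ref{div} give
$$c_\e V\le\la(P_t-1)(\eta v),1_U\ra=-\int_0^t\la\sa\nabla(\eta v),\nabla P_q^*1_U\ra\,dq\le Cr\sqrt V\,\|e^{-\varphi}\nabla(\eta v)\| .$$
On the other hand, by (D),
$$\|e^{-\varphi}\nabla(\eta v)\|^2\le C\sum_{B(y,3Kr)}|\nabla v|^2+Ce^{-K}K^nV/r^2 .$$
For large $K$ the last term is absorbed, and \eqref{cap} follows.

\subsection{The Poincar\'e inequality}
Let $v:Y\to\br$, and let $\mathrm{med}(B)$ denote a median of $v$ on the ball $B$. Suppose that $B'\subset B=B(y,r)$ are balls with $|B'|\ge2\e|B|$. Truncate $v$ between the two medians, normalize it affinely, and apply \eqref{cap}. This gives
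$$|\mathrm{med}(B)-\mathrm{med}(B')|^2\le\frac{Cr^2}{V(y,r)}\sum_{B(y,Cr)}|\nabla v|^2 .$$
For $y'\in B(y,r)$, apply this inequality to $B(y,r)\subset B(y',2r)$, and to consecutive members of the chain $B(y',2^{1-j}r)$, $j\ge0$. The chain ends in the single point $y'$. With $r_j=C2^{-j}r$, we get
$$|v(y')-\mathrm{med}(B(y,r))|\le C\sum_{j\ge0}2^{-j}r\Big(\frac1{V(y',r_j)}\sum_{B(y',r_j)}|\nabla v|^2\Big)^{1/2}.$$
By Fubini's theorem and (D), the sum over $y'\in B(y,r)$ of each expression in parentheses is at most $C\sum_{B(y,C'r)}|\nabla v|^2$. Minkowski's inequality now gives (P). This completes the proof of Theorem \ref{conv}. \qed

\end{document}
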